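\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainpro}[mainthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\begin{document}

\title{A local limit theorem for volumes of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact asymptotic of the probability that the volume of a random mapping torus, or of a random Heegaard splitting, lies in a given window of bounded length. The formula is uniform over windows at up to a small linear distance from the mean. We also prove an Edgeworth expansion, compute the expected volume up to an exponentially small error, and show that its growth rate is an analytic function of the driving measure.
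\end{abstract}

\maketitle

\section{Introduction}

Fix a closed orientable surface $\Sigma$ of genus $g\ge2$, bounding a handlebody $H$. An element $f$ of the mapping class group $G=\mathrm{Mod}(\Sigma)$ determines a \emph{mapping torus} $T_f$ and a \emph{Heegaard splitting} $M_f=H\cup_fH$. The letter $X$ will stand for either $T$ or $M$. By $\vol(X_f)$ we mean the simplicial volume, normalized to equal the hyperbolic volume when $X_f$ is hyperbolic.

Let $\mu$ be a probability measure on $G$ whose support $S$ is finite and generates $G$ as a semigroup. Let $\omega_n=s_1\cdots s_n$, where the $s_i$ are independent with law $\mu$. Dunfield and Thurston \cite{DT} conjectured that the resulting random 3-manifolds are hyperbolic, with linearly growing volume. Hyperbolicity is a theorem of Maher \cite{Ma10,Ma11}, and Brock's estimates \cite{Br03,Br} give the order of growth for mapping tori. Viaggi \cite{Vi} proved, for symmetric $S$, the \emph{law of large numbers}
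\[
\vol(X_{\omega_n})/n\longrightarrow v>0\quad\text{almost surely},
\]
with the same $v=v(\mu)$ for both families. His proof rests on almost isometric models, which are developed further in \cite{HV,FSV}, and it locates the volume up to an error $o(n)$.

We describe the distribution of the volume down to windows of bounded length. The main result is a \emph{local limit theorem} that remains valid in the regime of large deviations.

\begin{mainthm}\label{local}
There are $v,\delta>0$ and real analytic functions $I$, $A_T$, $A_M$ on $[v-\delta,v+\delta]$, with $I(v)=I'(v)=0$, $I''>0$, $A_X>0$ and $A_X(v)=1$, such that for every $h>0$
\[
\PP\big[an\le\vol(X_{\omega_n})\le an+h\big]\sim A_X(a)\sqrt{\frac{I''(a)}{2\pi n}}\;e^{-nI(a)}\int_0^he^{-I'(a)y}\,dy
\]
as $n\to\infty$, uniformly in $a\in[v-\delta,v+\delta]$.
\end{mainthm}

Put $\sigma^2=1/I''(v)$. For bounded $y$, the window of length $h$ at $nv+y\sigma\sqrt n$ therefore has probability asymptotic to $he^{-y^2/2}/\sigma\sqrt{2\pi n}$. The law of large numbers and the central limit theorem are both consequences. The latter holds with the optimal rate $n^{-1/2}$, and we identify the term of that order.

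\begin{mainthm}\label{edgeworth}
There are $b_T,b_M,\Lambda_3\in\mathbb R$ and $\theta<1$ such that
\[
\EE\vol(X_{\omega_n})=nv+b_X+O(\theta^n)
\]
and, uniformly in $y\in\mathbb R$,
\[
\PP\Big[\frac{\vol(X_{\omega_n})-nv}{\sigma\sqrt n}\le y\Big]=\mc N(y)-\frac{e^{-y^2/2}}{\sqrt{2\pi n}}\Big(\frac{b_X}{\sigma}+\frac{\Lambda_3(y^2-1)}{6\sigma^3}\Big)+o\Big(\frac1{\sqrt n}\Big),
\]
where $\mc N$ is the standard normal distribution function. The constants $v$ and $\sigma$ are real analytic in $\mu$ on the open simplex of measures with support $S$.
\end{mainthm}

Both theorems come from the following description of the Laplace transform $Z_n(z)=\EE\,e^{z\vol(X_{\omega_n})}$.

\begin{mainthm}\label{laplace}
There are $\delta_0>0$, $\theta<1$ and functions $\Lambda,\psi_T,\psi_M$, holomorphic near $\{|z|\le\delta_0\}$, with $\Lambda(0)=0$ and $\psi_X(0)=1$, such that:
\begin{enumerate}
\item $Z_n(z)=e^{n\Lambda(z)}\big(\psi_X(z)+O(\theta^n)\big)$, uniformly for $|z|\le\delta_0$.
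\item $e^{-n\Lambda(\re z)}Z_n(z)\to0$ exponentially fast, uniformly on compact subsets of $\{|\re z|\le\delta_0,\ \im z\ne0\}$.
\end{enumerate}
\end{mainthm}

By (2) and Weyl's criterion, $\vol(X_{\omega_n})$ also equidistributes modulo every positive real number.

A local theorem is sensitive to bounded errors, so coarse additivity of the volume is not enough for it. We need to know that distant parts of the word $s_1\cdots s_n$ interact \emph{exponentially} little. There are three steps.

The first concerns the renormalized volume $V(f)$ of the quasi-fuchsian manifold with conformal boundary $(o,fo)$. The inflexibility theorem of Brock and Bromberg \cite{BB11} shows that the effects on $V(f)$ of changing the two ends of $f$ are nearly independent (Proposition \ref{decoupling}). This gives a spectral gap for a transfer operator acting on functions on $G$. Dehn filling produces arbitrarily small nonzero differences of volumes, and these rule out lattice behaviour.

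The second step is a similar statement for closed manifolds: distant Dehn fillings change the volume nearly additively (Proposition \ref{fillings}). The third uses it to show that $\vol(X_{\omega_n})-V(\omega_n)$ is determined by the two ends of the word, up to an exponentially small error (Proposition \ref{boundary}).

Several tools are borrowed. Cutting, gluing and comparing volumes by \cite{BCG} follows \cite{Vi}. The use of maximally cusped blocks to study Heegaard splittings comes from Feller, Sisto and Viaggi \cite{FSV}, and differences of renormalized volumes were used as horofunctions by Masai \cite{Mas}. The operator method is that of Le Page \cite{LP}, with weights in the spirit of Hennion and Herv\'e \cite{HH}. For central limit theorems for \emph{distances} in hyperbolic groups and in Teichm\"uller space, see \cite{Bj,Ho}.

It is natural to ask whether Theorem \ref{local} holds at all levels $a$, with one rate function for the two families. This is false.

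\begin{mainpro}\label{range}
There are a symmetric $\mu$ as above and $a\in(0,v)$ such that
\[
\limsup_{n\to\infty}\tfrac1n\log\PP\big[\vol(T_{\omega_n})\le an+1\big]<\liminf_{n\to\infty}\tfrac1n\log\PP\big[an\le\vol(M_{\omega_n})\le an+1\big].
\]
\end{mainpro}

\subsection*{Outline}
Section \ref{sec:qf} treats the renormalized volume, and Section \ref{sec:glue} treats cusped blocks and their fillings. Both are deterministic. Section \ref{sec:rw} compares the volume of a random 3-manifold with $V(\omega_n)$. The four results above are proved in Section \ref{sec:llt}, and Section \ref{sec:qn} lists what remains open.

\section{Quasi-fuchsian manifolds}\label{sec:qf}

\subsection{Notation}
The letters $C,c$ denote positive constants that may change from line to line. They may depend on $\Sigma$, $\mu$ and choices already fixed, but not on the words considered. A \emph{word} is a finite sequence in $S$. We use the same symbol for a word and its product, and write $\len$ for the number of letters.

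The curve graph $\mc C$ of $\Sigma$ is Gromov hyperbolic, and its loxodromic mapping classes are exactly the pseudo-Anosov ones \cite{MM}. Fix a pants decomposition $P$ and a curve $p\in P$. Let $\tau$ be the product of the right Dehn twists about the curves of $P$. For $x,y\in G$ put
\[
|x|=d_{\mc C}(p,xp),\qquad(x\cdot y)=\tfrac12\big(|x|+|y|-|x^{-1}y|\big).
\]
Thus $(x\cdot y)$ is the Gromov product of $xp$ and $yp$ at $p$. We also allow $y\in\partial\mc C$.

\subsection{Renormalized volume}
For $Y,Y'$ in Teichm\"uller space $\mc T$, let $Q(Y,Y')$ be the quasi-fuchsian manifold with these conformal boundaries. Let $V_R(Y,Y')$ be its renormalized volume, and let $q(Y,Y')$ be the Schwarzian derivative of the projective structure it induces on $Y$. We use three standard facts, see \cite{KS,Sch,KM}.
\begin{itemize}
\item $V_R$ is symmetric and $G$-invariant, and differs from the volume of the convex core by a bounded amount.
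\item The differential of $V_R(\cdot,Y')$ at $Y$ is a universal multiple of $\re q(Y,Y')$.
\item $\|q\|_\infty\le3/2$, by Nehari's inequality.
\end{itemize}
Fix $o\in\mc T$ and set $V(f)=V_R(o,fo)-V_R(o,o)$. For pseudo-Anosov $f$ we have, by \cite{KM,BB16} or \cite[Proposition 3]{Vi},
\begin{equation}\label{iteration}
\vol(T_f)=\lim_{k\to\infty}V(f^k)/k.
\end{equation}

\subsection{Inflexibility}
The \emph{width} of a quasi-fuchsian manifold is the distance between the two boundary components of its convex core.

\begin{thm}[Brock--Bromberg {\cite[Sections 6 and 7]{BB11}}]\label{bb}
\leavevmode
\begin{enumerate}
\item Suppose that simple closed curves $\alpha,\beta$ are represented by loops of length at most $L$ in the quotient of a Kleinian surface group. Then these loops are at distance at least $c\,d_{\mc C}(\alpha,\beta)-C$, where $c,C$ depend only on $\Sigma$ and $L$. Likewise, the width of $Q(Y,Y')$ is at least $c\,d_{\mc C}(\alpha,\beta)-C$ for systoles $\alpha$ of $Y$ and $\beta$ of $Y'$.
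\item Let $(Y'_t)_{t\in[0,1]}$ be a Teichm\"uller segment of length at most $L$ such that every $Q(Y,Y'_t)$ has width at least $d$. Then $\|q(Y,Y'_0)-q(Y,Y'_1)\|_\infty\le Ce^{-d}$, where $C$ depends only on $\Sigma$, $L$ and a lower bound for the injectivity radius of $Y$.
\end{enumerate}
\end{thm}

Part (2) is their inflexibility theorem for Schwarzian derivatives, applied to the visual extension of the deformation. That theorem requires an $L^2$-bound for the harmonic strain field on the union of the end facing $Y$ and the unit neighbourhood of the convex core. The field and its derivative are bounded, and are $O(e^{-2r})$ at depth $r$ in that end. So they are square integrable there, and the boundary formula of \cite[Section 3]{BB11} bounds their norms in terms of $L$ and the genus.

\begin{pro}\label{decoupling}
There is $c_1>0$ such that for all $f\in G$ and $s,s'\in S\cup S^{-1}$ we have $|V(sf)-V(f)|\le C$, $|V(fs')-V(f)|\le C$ and
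\[
|V(sfs')-V(sf)-V(fs')+V(f)|\le Ce^{-c_1|f|}.
\]
\end{pro}

\begin{proof}
Nehari's inequality makes $V_R$ Lipschitz in each variable for the Teichm\"uller metric. This gives the first two bounds.

Let $Y_t$ be the Teichm\"uller segment from $o$ to $s^{-1}o$. The last expression is the increment of $V_R(Y_t,fs'o)-V_R(Y_t,fo)$ along this segment. It is therefore at most
\[
C\sup_t\|q(Y_t,fs'o)-q(Y_t,fo)\|_\infty.
\]
The $Y_t$ lie in a fixed compact set, and the segment from $fo$ to $fs'o$ has bounded length. By Theorem \ref{bb}(1), all the manifolds involved have width at least $c|f|-C$. Now apply Theorem \ref{bb}(2).
\end{proof}

\subsection{Straight words}
Call a word \emph{$(\kappa,b)$-straight} if each of its subwords $y$ satisfies $|y|\ge\kappa\len y-b$. Put $J(x,y)=V(xy)-V(x)-V(y)$.

\begin{lem}\label{straight}
Fix $\kappa\in(0,1]$.
\begin{enumerate}
\item If $xyz$ is $(\kappa,b)$-straight, then
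\[
|V(xyz)-V(xy)-V(yz)+V(y)|\le C_\kappa e^{c_1(b-\kappa\len y)}.
\]
\item If all powers of $w=xyz$ are $(\kappa,b)$-straight and $\len x,\len z\ge k\ge1$, then $w$ is pseudo-Anosov and
\[
|\vol(T_w)-V(w)-J(z,x)|\le C_\kappa e^{c_1(b-\kappa k)}.
\]
\item There are $\kappa'\in(0,\kappa]$ and $A\ge1$ with the following property. If $b\ge1$ and all subwords of $w$ of length at most $Ab$ are $(\kappa,b)$-straight, then $w$ is $(\kappa',Ab)$-straight.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Add the letters of $x$ and $z$ one at a time. The expression becomes a double sum of the second differences in Proposition \ref{decoupling}, taken at subwords of lengths $\len y+i+j$ with $i,j\ge0$. Sum the geometric series.

(2) The element $w$ is loxodromic, hence pseudo-Anosov. Two applications of (1), with middle words $z$ and $x$, compare $J(w^i,w)$ with $J(z,w)$, and the latter with $J(z,x)$. So for every $i\ge1$ the difference $V(w^{i+1})-V(w^i)$ equals $V(w)+J(z,x)$ up to the stated error. Average over $i$ and use \eqref{iteration}.

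(3) Divide the metric of $\mc C$ and the parameter of the path by $b$. This does not increase the hyperbolicity constant. The claim becomes the local-to-global property of quasi-geodesics \cite[Chapter 3, Theorem 1.4]{CDP}.
\end{proof}

\section{Gluing and volume}\label{sec:glue}

\subsection{Blocks and necks}
Let $\mc D\subset\mc C$ be the set of curves that bound discs in $H$. We regard $M_f$ as $\Sigma\times[0,1]$ with a handlebody of disc set $\mc D$ attached below and one of disc set $f\mc D$ attached above. A \emph{block} is a pared manifold of one of two kinds:
\begin{itemize}
\item $\Sigma\times[0,1]$, with a pants decomposition on each side, the two having no curve in common;
\item a handlebody, with a pants decomposition of its boundary at distance at least $3$ from its disc set.
\end{itemize}
Blocks have incompressible free boundary and are acylindrical. For the second kind, recall that an essential annulus in a handlebody is disjoint from some essential disc. By Thurston's hyperbolization theorem \cite{Mo}, a block has a hyperbolic structure of finite volume in which the curves are rank one cusps and the pairs of pants are totally geodesic. If $|f|\ge3$, then $P$ and $fP$ have no common curve, and we denote by $U(f)$ the volume of the block between them.

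A \emph{neck} in $M_f$ or $T_f$ is a pants decomposition on a level surface. Remove the curves of finitely many necks, lying on different levels, and suppose that the remaining pairs of pants cut the manifold into blocks. Thrice-punctured spheres are rigid, so the blocks can be glued by isometries. The resulting structure is complete, because each peripheral group is abelian and contains a parabolic. Hence \emph{the drilled manifold is hyperbolic, and its volume is the sum of the volumes of its blocks}.

\subsection{The shape of a neck}
We mark the level surface of a neck so that the neck is $P$. Each of the two adjacent blocks then gives a representation $\rho:\pi_1(\Sigma)\to\mathrm{PSL}_2(\mathbb C)$.

For each curve of $P$, choose a representative $\alpha\in\pi_1(\Sigma)$. Choose also $\beta_1,\beta_2$ such that $\langle\alpha,\beta_1\rangle$ and $\langle\alpha,\beta_2\rangle$ are the pants groups on the two sides of the axis of $\alpha$, with $\beta_i$ peripheral in its pair of pants. Conjugate $\rho$ so that $\rho(\alpha)$ is $w\mapsto w+1$, and define
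\[
\zeta_\alpha(\rho)=\operatorname{Fix}\rho(\beta_2)-\operatorname{Fix}\rho(\beta_1)\in\mathbb C.
\]
This is a version of Kra's plumbing coordinate \cite{Kra}. Recall that the \emph{normalized length} of a slope on a cusp torus is its length divided by the square root of the area.

\begin{lem}\label{shape}
Let $\rho^-,\rho^+$ be the representations of the blocks below and above a neck. The meridian of the cusp $\alpha$ has normalized length at least $|\zeta_\alpha(\rho^+)-\zeta_\alpha(\rho^-)|^{1/2}$. Changing the marking of a block by $\tau^K$ adds $\pm K$ to $\zeta_\alpha$, with a sign independent of $K$.
\end{lem}

\begin{proof}
Base the fundamental group in the first pair of pants, so that $\rho^+$ and $\rho^-$ agree on $\langle\alpha,\beta_1\rangle$. The two copies of $\beta_2$ pass above and below the drilled curve, so they are conjugate by its meridian. The meridian is thus the translation by $\pm\zeta$, where $\zeta=\zeta_\alpha(\rho^+)-\zeta_\alpha(\rho^-)$. The cusp lattice is $\mathbb Z+\zeta\mathbb Z$, and the squared normalized length is $|\zeta|^2/|\im\zeta|\ge|\zeta|$.

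Finally, $\tau$ is represented by an automorphism that fixes $\alpha$ and $\beta_1$ and conjugates $\beta_2$ by $\alpha^{\pm1}$.
\end{proof}

Fix a pseudo-Anosov class $\varphi$, with attracting and repelling points $\xi^+,\xi^-\in\partial\mc C$. Consider the shadows $\mc S^\pm=\{f\in G:(f\cdot\xi^\pm)\ge r\}$.

\begin{lem}\label{shadow}
There is $R$ such that the following holds for all large $r$. If $f\in\mc S^+\cup\mc S^-$, then $|f|\ge3$, and the block between $P$ and $fP$ satisfies $|\zeta_\alpha|\le R$ for every $\alpha\in P$.
\end{lem}

\begin{proof}
The first assertion is clear. If the second fails, there are $f_k$ with $f_kp\to\xi$, where $\xi\in\{\xi^+,\xi^-\}$, whose blocks have representations $\rho_k$ with $\zeta_\alpha(\rho_k)\to\infty$.

By Klarreich's theorem \cite{Kl}, a subsequence of the curves $f_kp$, suitably weighted, converges to a measured lamination with support $\xi$. This lamination and $P$ bind $\Sigma$. Both $P$ and $f_kp$ have length zero for $\rho_k$. Thurston's double limit theorem says that if two sequences of weighted multicurves converge to a binding pair and have bounded $\rho_k$-lengths, then the Kleinian surface groups $\rho_k$ have an algebraically convergent subsequence \cite{Th}, \cite[Theorem 3.2]{Le}.

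In the limit, $\alpha$ and $\beta_i$ are parabolics with different fixed points, since the limit is discrete and faithful. So $\zeta_\alpha(\rho_k)$ converges along the subsequence, a contradiction.
\end{proof}

\begin{lem}\label{nonlattice}
For every $\eta>0$ there are pseudo-Anosov words $w,w'$ of the same length with $0<|\vol(T_w)-\vol(T_{w'})|<\eta$.
\end{lem}

\begin{proof}
Take $f$ with $|f|\ge3$. The manifolds $T_{f\tau^K}$ are Dehn fillings of one hyperbolic manifold, of volume $U(f)$. By Lemma \ref{shape} all the slopes tend to infinity with $K$. By Thurston's Dehn filling theorem, for large $K$ these fillings are hyperbolic, and their volumes are smaller than $U(f)$ and converge to it.

Fix words for $f$, for $\tau$, and for the identity, the last of length $k>0$. If $K$ and $K'$ are multiples of $k$, then the words for $f\tau^K$ and $f\tau^{K'}$ can be padded to the same length. Take $K$ large and $K'$ much larger.
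\end{proof}

\subsection{Distant fillings}
Fix a small Margulis constant $\ep_0$. In this subsection a \emph{cusp} is a noncompact component of the $\ep_0$-thin part. Fix $\ep_1>0$ such that every point within distance $3$ of the $\ep_0$-thick part is $\ep_1$-thick. The manifold $N$ will be hyperbolic, of finite volume, with at most $12(g-1)$ cusps.

\begin{thm}[Hodgson--Kerckhoff, Brock--Bromberg]\label{drilling}
There are $L_0,C,c>0$ such that every filling of some cusps of $N$, along slopes of normalized length at least $L_0$, is hyperbolic. If all cusps are filled, there is a diffeomorphism $\Phi$ from the complement of horoball neighbourhoods inside the cusps of $N$ to the complement of tubes about the cores, compatible with the filling, with the following property. At each $\ep_1$-thick point at distance $d\ge1$ from the cusps, the bilipschitz constant of $\Phi$ is at most $1+Ce^{-cd}$.
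\end{thm}

Indeed, by \cite{HK} (see also \cite{FPS}) the filling is hyperbolic and the cores are geodesics of total length $O(L_0^{-2})$. So they have embedded tubes as wide as we wish. Then \cite[Theorems 3.1 and 3.2]{BB17} apply to the cone deformation from angle $2\pi$ to angle $0$. There thickness and distance are measured in the filled manifold, but the map is uniformly bilipschitz, so we may measure them in $N$.

We fix $L_0$, and call a slope \emph{long} if its normalized length is at least $L_0$.

\begin{pro}\label{fillings}
There are $C,c>0$ with the following property. Divide the cusps of $N$ into two families at distance $D\ge C\log(2+\vol N)$ from each other. Let $\ba$ and $\bb$ be systems of long slopes on the two families. Then
\[
\big|\vol N(\ba,\bb)-\vol N(\ba)-\vol N(\bb)+\vol N\big|\le C\vol(N)\,e^{-cD}.
\]
\end{pro}

\begin{proof}
Let $\ba',\bb'$ be other systems of long slopes, and put $M_1=N(\ba,\bb)$ and $M_2=N(\ba',\bb')$. We show that
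\begin{equation}\label{swap}
\vol N(\ba,\bb')+\vol N(\ba',\bb)\le\vol M_1+\vol M_2+C\vol(N)\,e^{-cD}.
\end{equation}
Exchanging $\bb$ and $\bb'$ gives the opposite inequality. We then let $\ba',\bb'$ tend to infinity and conclude by Thurston's Dehn filling theorem.

\textbf{Where to cut.} Any two points on the boundary of a Margulis tube are at distance $O(\log(2+\vol N))$ in $N$. This is clear if the tube has radius at most $1$. Otherwise its boundary is a flat torus with injectivity radius bounded below and area $O(\vol N)$, so of diameter $d=O(\vol N)$. Moving inwards by $\log(2+d)$, we either come within bounded distance of the core or reach a torus of bounded diameter.

Let $E$ be the closed $D/2$-neighbourhood of the first family of cusps, together with all closed Margulis tubes that meet it. Its frontier $F$ lies in the $\ep_0$-thick part. By the previous paragraph, $F$ is at distance at least $D/3$ from all cusps. Write $F_t$ for the $t$-neighbourhood of $F$. Mollifying the indicator function of $E$, we get $\chi:N\to[0,1]$ of uniformly bounded $C^2$-norm that agrees with this indicator outside $F_1$.

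\textbf{Smoothing.} Let $\Phi_i$ be the map to $M_i$ given by Theorem \ref{drilling}. On $F_3$ it is locally $(1+\eta)$-bilipschitz, with $\eta=Ce^{-cD}$. On each ball of a fixed small radius it is therefore within $O(\eta)$ of an isometry, as one sees by locating points by their distances from the vertices of a regular simplex. The isometries attached to overlapping balls are $O(\eta)$-close, and so are their derivatives up to order three.

Patch these isometries by the centre of mass construction, using a partition of unity with uniformly bounded derivatives. We obtain a smooth map $\Psi_i:F_2\to M_i$ that is $O(\eta)$-close to $\Phi_i$ and pulls back the metric $g_i$ of $M_i$ to a metric $O(\eta)$-close in $C^2$ to that of $N$. It is injective on balls of a definite size and close to $\Phi_i$, so it is an embedding.

\textbf{Gluing.} Define $\chi_i:M_i\to[0,1]$ to be $\chi\circ\Psi_i^{-1}$ on $\Psi_i(F_{3/2})$ and $\chi\circ\Phi_i^{-1}$ elsewhere, extended by constants over the filling tubes. This is smooth because $\chi$ is locally constant outside $F_1$. Glue $\{\chi_1>0\}\subset M_1$ to $\{\chi_2<1\}\subset M_2$ along $\{0<\chi<1\}$ by $\Psi_2\Psi_1^{-1}$. The result is a closed oriented manifold $\widehat M$. Give it the metric $\chi\Psi_1^*g_1+(1-\chi)\Psi_2^*g_2$ on the overlap, and the hyperbolic metrics elsewhere. Its sectional curvatures are $-1+O(\eta)$.

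There is a map $\widehat M\to N(\ba,\bb')$ of degree one. Use $\Psi_i^{-1}$ on the overlap and $\Phi_i^{-1}$, extended over the filling tubes, far from it, and interpolate along short geodesics. The theorem of Besson, Courtois and Gallot \cite{BCG} says that a closed 3-manifold with $\mathrm{Ric}\ge-2$ has at least the volume of any closed hyperbolic 3-manifold onto which it maps with nonzero degree. After rescaling, it gives
\[
\vol N(\ba,\bb')\le(1+C\eta)\vol\widehat M.
\]
The two complementary parts glue in the same way to a manifold $\widehat M'$ that maps to $N(\ba',\bb)$. By construction
\[
\vol\widehat M+\vol\widehat M'\le(1+C\eta)(\vol M_1+\vol M_2).
\]
Since $\vol M_i\le\vol N$, this proves \eqref{swap}.
\end{proof}

\section{Random walks}\label{sec:rw}

\subsection{Linear progress}
Maher \cite{Ma12} proved the following for every finitely supported measure on $G$ that generates a non-elementary subgroup. There are $\kappa\in(0,1]$ and $C,c>0$ such that, for all $n$, $t\ge0$ and $x\in G$,
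\begin{equation}\label{maher}
\PP\big[|\omega_n|\le\kappa n\big]\le Ce^{-cn},\qquad\PP\big[(\omega_n^{\pm1}\cdot x)\ge t\big]\le Ce^{-ct}.
\end{equation}
For our measures, Lubotzky, Maher and Wu \cite{LMW} proved in addition that
\begin{equation}\label{lmw}
\PP\big[d_{\mc C}(\mc D,\omega_n\mc D)\le cn\big]\le Ce^{-cn}.
\end{equation}

\begin{lem}\label{lyapunov}
For every small $\ep>0$ there are $C$ and $\theta<1$ such that, for all $x\in G$, both $e^{-\ep|\omega_nx|}$ and $e^{-\ep|x\omega_n|}$ have $L^2$-norm at most $C\theta^ne^{-\ep|x|}$.
\end{lem}

\begin{proof}
We have $|\omega_nx|=|\omega_n|+|x|-2(\omega_n^{-1}\cdot x)$. By the Cauchy--Schwarz inequality,
\[
\EE e^{-2\ep|\omega_nx|}\le e^{-2\ep|x|}\big(\EE e^{-4\ep|\omega_n|}\big)^{1/2}\big(\EE e^{8\ep(\omega_n^{-1}\cdot x)}\big)^{1/2}.
\]
By \eqref{maher}, the first expectation on the right decays exponentially, and the second is bounded when $8\ep<c$. The other case is symmetric.
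\end{proof}

\subsection{Finding necks}
Let $R$ be as in Lemma \ref{shadow}. No nontrivial power of $\tau$ fixes $\xi^+$, so we can fix an integer $K_0\ge2R+L_0^2$ with $\tau^{K_0}\xi^+\ne\xi^-$. We then fix $r$ so large that Lemma \ref{shadow} applies and that the products $(y\cdot\tau^{K_0}y')$, for $y\in\mc S^-$ and $y'\in\mc S^+$, are bounded. Since $\tau$ fixes $p$, this gives
\begin{equation}\label{junction}
|y\tau^{K_0}y'|\ge|y|+|y'|-C\qquad\text{whenever }y^{-1}\in\mc S^-,\ y'\in\mc S^+.
\end{equation}

\begin{lem}\label{necks}
Let $3m\le n\le7m$. Outside an event of probability at most $Ce^{-cm}$, the word $\omega_n$ factors as $f_0f_1f_2f_3f_4$ in such a way that:
\begin{enumerate}
\item The words $f_0,f_1$ lie within the first $m$ letters, and $f_3,f_4$ lie within the last $m$. They are given by a rule that depends only on $m$ and these letters. Moreover $\len f_0,\len f_4\le m/3$ and $\len f_1,\len f_3\ge m/5$.
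\item Every prefix of $f_1f_2f_3$ of length at least $C$ lies in $\mc S^+$, and the inverse of every suffix of length at least $C$ lies in $\mc S^-$.
\item The four decompositions $P_j=f_0\cdots f_{j-1}P$ are at distance at least $3$ from $\mc D$ for $j=1,2$, and from $\omega_n\mc D$ for $j=3,4$. Placed on successive levels, they cut $M_{\omega_n}$ into blocks, and all their meridians are long.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an integer $K_1>2(R+L_0^2)$ and let $\mc K=\{0,K_1,\dots,(3g-3)K_1\}$. Given any block below $P$, some $K\in\mc K$ has the property that, after the marking is changed by $\tau^K$,
\begin{equation}\label{pigeon}
|\zeta_\alpha|\ge R+L_0^2\qquad\text{for all }\alpha\in P.
\end{equation}
Indeed, by Lemma \ref{shape} each of the $3g-3$ curves excludes at most one element of $\mc K$.

\textbf{Trials.} Regard $s_1,\dots,s_n$ as the beginning of an infinite independent sequence. Suppose that at a stopping time $i$ the past determines a block below $\omega_iP$. Choose $K\in\mc K$ as in \eqref{pigeon}, by a fixed rule. If the relevant pared manifold is not a block, take $K=0$. The \emph{trial} starting at $i$ makes three demands.
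\begin{itemize}
\item The next letters spell a fixed word for $\tau^K$. The time at which this word ends is the \emph{neck} of the trial.
\item The letters after that spell a fixed word for $\varphi^N$.
\item For each $k\ge0$, the product $y_k$ of the following $k$ letters satisfies $|\varphi^Ny_k|\ge r_1+\kappa_1k$.
\end{itemize}
The trial fails at the first time a demand is violated, and a new trial then starts. It succeeds if it never fails.

We now choose $\kappa_1$, $r_1$ and $N$, in this order. By Lemma \ref{lyapunov}, for one fixed small $\ep$,
\[
\PP\big[|\varphi^Ny_k|<r_1+\kappa_1k\big]\le C(\theta e^{\ep\kappa_1})^k\,e^{\ep(r_1-|\varphi^N|)}.
\]
Take $\kappa_1>0$ with $\theta e^{\ep\kappa_1}<1$. In a hyperbolic space every chain satisfies
\[
e^{-\ep'(x_0\cdot x_k)}\le C\sum_{i<k}e^{-\ep'(x_i\cdot x_{i+1})}
\]
for a fixed small $\ep'$. So in a successful trial $(\varphi^N\cdot\varphi^Ny_k)\ge r_1-C$ for all $k$. If $r_1$ and $N$ are large, it follows that \emph{all the $\varphi^Ny_k$ lie in $\mc S^+$}. Enlarging $N$, we also make the sum over $k$ of the probabilities above at most $1/2$.

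Conditionally on the past, a trial now succeeds with probability at least some $q>0$, and it fails after exactly $k$ steps with probability at most $Ce^{-ck}$. For small $\eta>0$, the expectation of $e^{\eta\cdot\mathrm{duration}}$ over the event of failure is then at most $1-q/2$. Summing over the number of failures, we see that the waiting time until the start of a successful trial has an exponential tail.

\textbf{The four necks.} Start a series of trials at time $\lceil m/8\rceil$, using the handlebody with disc set $\mc D$ and decomposition $\omega_iP$. Let $n_1$ be the neck of the trial in progress at time $\lceil m/2\rceil$. At that time start a second series, using the block between $\omega_{n_1}P$ and $\omega_iP$. Let $n_2$ be the neck of the trial of this series in progress at time $m$. Where these rules make no sense, make arbitrary choices depending on the past.

Outside an event of probability $Ce^{-cm}$, these two trials are successful, and they start before times $m/4$ and $3m/4$ respectively. By \eqref{lmw} we may also assume that $d_{\mc C}(\mc D,\omega_iP)\ge3$ for all $i\in[m/8,m]$.

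Run the same procedure on $s_n^{-1},s_{n-1}^{-1},\dots$, with $\varphi^{-1}$ and $\mc S^-$ in place of $\varphi$ and $\mc S^+$. This gives $n_4$ and then $n_3$. Cut $\omega_n$ at $n_1,\dots,n_4$. For large $m$, statements (1) and (2) hold by construction.

We have $f_1,f_2\in\mc S^+$. So at each of the first two necks the upper block has $|\zeta_\alpha|\le R$, while the lower one satisfies \eqref{pigeon}. By Lemma \ref{shape} the meridians are long. The other two necks are symmetric, since $f_3^{-1},f_2^{-1}\in\mc S^-$.
\end{proof}

\subsection{The contribution of the ends}
The manifold $X_{\omega_n}$ has a triangulation with $O(n)$ tetrahedra, so $\vol(X_{\omega_n})\le Cn$. Also $|V(\omega_n)|\le Cn$ by Proposition \ref{decoupling}.

\begin{pro}\label{boundary}
For $X=T$ and for $X=M$ there are $c_0>0$ and functions $B_m:S^m\times S^m\to[-Cm,Cm]$ such that, for $3m\le n\le7m$,
\[
\EE\big|\vol(X_{\omega_n})-V(\omega_n)-B_m(s_1,\dots,s_m;s_{n-m+1},\dots,s_n)\big|\le Ce^{-c_0m}.
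\]
\end{pro}

\begin{proof}
We may assume that $m$ is large. Write $\approx$ for equality up to $O(e^{-cm})$. Call a quantity \emph{local} if it is given by a function of the first and last $m$ letters that does not depend on $n$. It suffices to prove that
\[
\vol(X_{\omega_n})\approx V(\omega_n)+\text{local}
\]
outside an event of probability $O(e^{-cm})$. We then truncate the local term at $\pm Cm$ and use the bounds above.

Let $\kappa$ be as in \eqref{maher}, let $\kappa',A$ be as in Lemma \ref{straight}(3), and put $b=\kappa'm/4A$. A cyclic subword of $\omega_n$ of length $k\le n$ has the law of $\omega_k$. By \eqref{maher}, we may therefore assume that every such subword $y$ satisfies
\begin{equation}\label{cyclic}
|y|\ge\kappa\len y-b/3.
\end{equation}
All powers of $\omega_n$ are then $(\kappa',\kappa'm/4)$-straight. For such words, the errors in Lemma \ref{straight}(1) and (2) are $O(e^{-cm})$ as soon as $\len y$, respectively $k$, is at least $m/2$.

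\textbf{Mapping tori.} Let $x$ and $z$ be the words formed by the first and the last $m$ letters. Lemma \ref{straight}(2) gives $\vol(T_{\omega_n})\approx V(\omega_n)+J(z,x)$, as required.

\textbf{Heegaard splittings.} Take the factorization of Lemma \ref{necks} and put $w=f_1f_2f_3\tau^{K_0}$, using a fixed word for $\tau^{K_0}$. We compare both $V(\omega_n)$ and $\vol(M_{\omega_n})$ with $\vol(T_w)$.

By \eqref{cyclic}, \eqref{junction} and Lemma \ref{necks}(2), all cyclic subwords of $w$ of length at most $m$ are $(\kappa,b)$-straight. So all powers of $w$ are $(\kappa',\kappa'm/4)$-straight. Write $f_1f_2f_3=xyz$, where $x$ and $z$ are the parts lying in the first and in the last $m$ letters of $\omega_n$. They are local and have length at least $m/2$. Lemma \ref{straight} gives
\begin{align*}
\vol(T_w)&\approx V(w)+J(z\tau^{K_0},x),\\
V(w)&\approx V(xyz)+V(z\tau^{K_0})-V(z),\\
V(\omega_n)&\approx V(xyz)+V(f_0x)-V(x)+V(zf_4)-V(z).
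\end{align*}
Hence $\vol(T_w)\approx V(\omega_n)+\text{local}$.

Now put $M=M_{\omega_n}$ and $T=T_w$. Superscripts will list the necks that are drilled. The manifold $T$ has three necks $1,2,3$, and is assembled from the three middle blocks of $M^{1234}$. Its necks $2$ and $3$ have the same adjacent blocks and the same meridians as in $M$. At its neck $1$, the upper block has $|\zeta_\alpha|\le R$ because $f_1\in\mc S^+$. The lower block has $|\zeta_\alpha|\ge K_0-R$ because $f_3^{-1}\in\mc S^-$. So all meridians of $T^{123}$ are long.

We apply Proposition \ref{fillings} to $M^{1234}$ with the families of necks $\{1,4\}$ and $\{2,3\}$, and to $T^{123}$ with the families $\{1\}$ and $\{2,3\}$. Let us check its hypothesis. Both manifolds have volume $O(m)$, since the drilled link lies in the 1-skeleton of a triangulation with $O(m)$ tetrahedra.

An embedded cusp meets a totally geodesic pair of pants in horocycles of length at most $4$. Hence every point of the cusps or of the pants of a neck lies on a loop of bounded length, in an adjacent block, homotopic to a curve of that neck. A path between the two families must cross the block of $f_1$ or that of $f_3$. By \eqref{cyclic} we have $|f_1|,|f_3|\ge\kappa m/10$, so by Theorem \ref{bb}(1) the path has length at least $cm$. We obtain
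\begin{align*}
\vol M&\approx\vol M^{23}+\vol M^{14}-\vol M^{1234},\\
\vol T&\approx\vol T^{23}+\vol T^{1}-\vol T^{123}.
\end{align*}
Each drilled manifold here is a union of blocks. In both lines the last two terms add up to
\[
U(f_1f_2f_3)-U(f_1)-U(f_2)-U(f_3).
\]
Therefore $\vol M-\vol T\approx\vol M^{23}-\vol T^{23}$. In this difference the block of $f_2$ cancels. What remains is the sum of the volumes of the handlebody blocks determined by $f_0f_1$ and $f_3f_4$, minus $U(f_3\tau^{K_0}f_1)$. This is local.
\end{proof}

\section{A local limit theorem for the volume}\label{sec:llt}

Throughout this section $z=u+it$ with $|u|\le1$.

\subsection{The transfer operator}
Fix a small $\ep\in(0,c_1]$, to be specified in Section \ref{sec:laplace}. For $s\in S\cup S^{-1}$, give the edge from $x$ to $xs$ in the Cayley graph of $G$ the length $e^{-\ep|x|}+e^{-\ep|xs|}$. Let $d_\ep$ be the resulting path metric, and put $W(x)=1+d_\ep(1,x)$. Summing the estimates of Lemma \ref{lyapunov} along paths gives
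\begin{equation}\label{drift}
\EE\,d_\ep(x,x\omega_n)\le Ce^{-\ep|x|},\qquad\|W(\omega_nx)\|_{L^2}\le C+C\theta^nW(x).
\end{equation}
For the second bound, go from $1$ to $\omega_n$ along the walk, and then follow the translate by $\omega_n$ of an almost shortest path from $1$ to $x$.

Let $\mc B$ be the Banach space of functions $F:G\to\mathbb C$ for which $\|F\|=|F|_W+[F]$ is finite, where
\[
|F|_W=\sup_x\frac{|F(x)|}{W(x)},\qquad[F]=\sup_{x,\ s\in S\cup S^{-1}}\frac{|F(xs)-F(x)|}{e^{-\ep|x|}W(x)}.
\]
The norm of $|F|$ is at most that of $F$. Integrating along paths gives
\begin{equation}\label{lipschitz}
|F(x)-F(y)|\le[F]\,d_\ep(x,y)\big(W(x)+d_\ep(x,y)\big).
\end{equation}

Put $\Delta(y,x)=V(yx)-V(x)$. If $y$ is a word of length $k$, Proposition \ref{decoupling} gives
\begin{equation}\label{cocycle}
|\Delta(y,x)|\le Ck,\qquad|\Delta(y,xs)-\Delta(y,x)|\le Ck\,e^{C\ep k}e^{-\ep|x|},
\end{equation}
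with $C$ independent of $\ep$. For $s\in S$, both left translation by $s$ and multiplication by $\Delta(s,\cdot)$ are therefore bounded on $\mc B$. So
\[
\mc L_zF(x)=\sum_{s\in S}\mu(s)\,e^{z\Delta(s,x)}F(sx)
\]
is a holomorphic family of bounded operators, and $\mc L_z^nF(x)=\EE\big[e^{z\Delta(\omega_n,x)}F(\omega_nx)\big]$. By the Cauchy--Schwarz inequality, Lemma \ref{lyapunov} and \eqref{drift},
\[
\EE\big[e^{-\ep|\omega_nx|}W(\omega_nx)\big]\le C\theta^ne^{-\ep|x|}W(x).
\]
Together with \eqref{cocycle}, this yields
\begin{equation}\label{ly}
[\mc L_z^nF]\le Ce^{C|u|n}\theta^n[F]+C_n|z|\,|F|_W.
\end{equation}

\begin{lem}\label{gap}
There is $\theta_1<1$ such that $\mc L_z^n=\lambda(z)^n\Pi_z+O(\theta_1^n)$ in operator norm, uniformly for $z$ near $0$. Here $\lambda$ and the rank one projection $\Pi_z$ are holomorphic, $\lambda(0)=1$, and $\Pi_0$ projects onto the constants.
\end{lem}

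\begin{proof}
By analytic perturbation theory it suffices to treat $z=0$. Let $\|F\|\le1$. By \eqref{ly} we have $[\mc L_0^nF]\le C\theta^n$. Hence $|\mc L_0^{n+1}F(1)-\mc L_0^nF(1)|\le C\theta^n$, and $\mc L_0^nF(1)$ converges to a limit $\nu_0(F)=O(1)$.

From \eqref{lipschitz} and \eqref{drift} respectively, $|\mc L_0^nF(x)-\nu_0(F)|$ is bounded both by $C\theta^nW(x)^2$ and by $C+C\theta^nW(x)$. Use the first bound when $W(x)\le\theta^{-n/2}$, and the second otherwise. This gives $\|\mc L_0^nF-\nu_0(F)\|\le C\theta^{n/2}$.
\end{proof}

For small real $u$, the number $\lambda(u)$ is positive and $\Pi_u=\lim\lambda(u)^{-n}\mc L_u^n$ is a positive operator. We write $\Pi_uF=\nu_u(F)h_u$, where $h_u=\Pi_u1\ge0$. The functional $\nu_u$ is positive, and $\nu_u(h_u)=1$.

\subsection{Aperiodicity}

\begin{pro}\label{aperiodic}
There is $\delta_1>0$ such that $\mc L_{u+it}$ has spectral radius less than $\lambda(u)$ whenever $|u|\le\delta_1$ and $t\ne0$.
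\end{pro}

\begin{proof}
Write $\lambda,h,\nu$ for $\lambda(u),h_u,\nu_u$, and put $\mc Q=\mc L_z/\lambda$. We will ask finitely many times that $|u|$ be small, each time independently of $t$.

\textbf{Quasi-compactness.} We have $|\mc Q^nF|\le\lambda^{-n}\mc L_u^n|F|$. So by Lemma \ref{gap},
\[
|\mc Q^nF|_W\le C\nu(|F|)+C(\theta_1/\lambda)^n\|F\|.
\]
By \eqref{ly}, there is $n_0$ such that $[\mc Q^{n_0}F]\le\frac12[F]+C_z|F|_W$ for small $u$. Iterating the second inequality and inserting the first, we find $\theta_2<1$ with
\begin{equation}\label{df}
\|\mc Q^nF\|\le C_z\big(\theta_2^n\|F\|+\nu(|F|)\big).
\end{equation}
The unit ball of $\mc B$ is totally bounded for the seminorm $\nu(|F|)$. Indeed, up to an error $O((\theta_1/\lambda)^n\|F\|)$, this seminorm is a multiple of $\mc L_u^n|F|(1)$, which involves only finitely many values of $F$. By \eqref{df} and Hennion's argument \cite{He}, the essential spectral radius of $\mc Q$ is at most $\theta_2$. The spectral radius is at most $1$. So it suffices to exclude an eigenfunction $F\ne0$ with $\mc QF=e^{i\vartheta}F$ and $\vartheta\in\mathbb R$.

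\textbf{The modulus of an eigenfunction.} By \eqref{df} we have $\nu(|F|)>0$, and we normalize so that $\nu(|F|)=1$. Then $|F|\le\lambda^{-n}\mc L_u^n|F|\to h$. So $E=h-|F|$ is nonnegative, and $\nu(E)=0$. For small $u$ it follows that
\begin{equation}\label{defect}
\EE\,E(\omega_n)\le e^{C|u|n}\mc L_u^nE(1)\le C(e^{C|u|}\theta_1)^n\longrightarrow0.
\end{equation}

The function $h$ is bounded away from zero on every set where $W$ is bounded. To see this, note that $\nu_0(h)\ge3/4$ for small $u$. On the given set we then have $\mc L_0^nh\ge1/2$ for some $n$, and $h=\lambda^{-n}\mc L_u^nh\ge\lambda^{-n}e^{-C|u|n}/2$.

For $x\in G$, choose $\varsigma(x)$ of modulus one with $\varsigma(x)F(x)=|F(x)|$. For a word $y$ of length $k$ put
\[
\Theta(y,x)=\varsigma(x)\,e^{-ik\vartheta}e^{it\Delta(y,x)}F(yx).
\]
Let $\mu(y)$ be the product of the weights of the letters of $y$. The two eigenvalue equations give
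\[
\lambda^kE(x)=\sum_{y\in S^k}\mu(y)\,e^{u\Delta(y,x)}\big(h(yx)-\re\Theta(y,x)\big).
\]
Since $|\Theta(y,x)|\le h(yx)$, every term is nonnegative, and
\begin{equation}\label{phase}
|\Theta(y,x)-h(yx)|^2\le2h(yx)\big(h(yx)-\re\Theta(y,x)\big)\le C_k\,h(yx)E(x).
\end{equation}

\textbf{Periodic words.} Let $w$ be a pseudo-Anosov word of length $k$. Since $|w^j|$ grows linearly, $(w^j)$ is a Cauchy sequence for $d_\ep$. By \eqref{drift}, \eqref{defect} and Markov's inequality, we can choose $x_j\in G$ such that
\[
d_\ep(w^j,w^jx_j)\to0,\qquad d_\ep(w^{j+1},w^{j+1}x_j)\to0,
\]
and such that $E(x_j)$ tends to zero as fast as we like.

By \eqref{lipschitz}, each function in $\mc B$ has one and the same limit along $w^j$, $w^jx_j$ and $w^{j+1}x_j$. For $h$ this limit is positive. For $\Delta(w,\cdot)$ it is $\lim\big(V(w^{j+1})-V(w^j)\big)$, which equals $\vol(T_w)$ by \eqref{iteration}. By \eqref{phase}, both $\Theta(w^j,x_j)$ and $\Theta(w^{j+1},x_j)$ converge to the limit of $h$. In particular the limit of $F$ is not zero. The quotient
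\[
\frac{\Theta(w^{j+1},x_j)}{\Theta(w^j,x_j)}=e^{-ik\vartheta}e^{it\Delta(w,w^jx_j)}\,\frac{F(w^{j+1}x_j)}{F(w^jx_j)}
\]
tends to $1$, so $e^{it\vol(T_w)}=e^{ik\vartheta}$. This holds for every pseudo-Anosov word of every length $k$, which contradicts Lemma \ref{nonlattice} with $\eta=2\pi/|t|$.
\end{proof}

The spectral radius is upper semicontinuous. So on each compact subset of $\{|u|\le\delta_1,\ t\ne0\}$ there are $C$ and $\theta_3<1$ with
\begin{equation}\label{uniform}
\|\mc L_z^n\|\le C\theta_3^n\lambda(u)^n.
\end{equation}

\subsection{The Laplace transform}\label{sec:laplace}

\begin{proof}[Proof of Theorem \ref{laplace}]
Put $Y_n=\vol(X_{\omega_n})$, and let $B_m$ be as in Proposition \ref{boundary}. Applying that proposition with $n=6m$ to both $m$ and $2m$, we get
\[
\EE|B_{2m}-B_m|\le Ce^{-c_0m}.
\]
The joint law of the first and last $2m$ letters does not depend on $n\ge4m$, so this holds for all such $n$.

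For $m$ a power of two, put $\Gamma_m=e^{zB_m}-e^{zB_{m/2}}$, with the convention $\Gamma_1=e^{zB_1}$. Then
\[
\EE|\Gamma_m|\le C(1+|z|)\,e^{(C|u|-c_0/2)m}.
\]
The largest power of two with $3m\le n$ exceeds $n/6$. Applying Proposition \ref{boundary} to it, we obtain
\begin{equation}\label{telescope}
Z_n(z)=\sum_{m\le n/3}\EE\big[e^{zV(\omega_n)}\Gamma_m\big]+O\big((1+|z|)\,e^{(C|u|-c_0/6)n}\big),
\end{equation}
where the sum is over powers of two.

Condition on the words $y$ and $y'$ formed by the first and the last $m$ letters, and put $F_y=e^{z\Delta(y,\cdot)}$. The $m$-th term of \eqref{telescope} equals
\[
\EE\big[\Gamma_m(y,y')\,e^{zV(y')}\,(\mc L_z^{n-2m}F_y)(y')\big].
\]
We have $W(y')\le1+2m$, and \eqref{cocycle} gives $\|F_y\|\le C(1+|z|)\,m\,e^{C(\ep+|u|)m}$. The constants in this exponent and $c_0$ do not depend on $\ep$. We now fix $\ep$, and then a bound for $|u|$, so small that
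\[
\EE\big[\,|\Gamma_m|\,e^{uV(y')}\,\|F_y\|\,W(y')\big]\le C(1+|z|)^2e^{-c_0m/4}.
\]

Note that $n-2m\ge n/3$, and that $\lambda(z)=1+O(|z|)$. Inserting \eqref{uniform} in \eqref{telescope} proves (2), with $\Lambda=\log\lambda$ and $\delta_0$ small. Inserting Lemma \ref{gap} proves (1), with
\[
\psi_X(z)=\sum_m\lambda(z)^{-2m}\,\EE\big[\Gamma_m(y,y')\,e^{zV(y')}\,(\Pi_zF_y)(y')\big].
\]
For small $z$ the $m$-th term of this series is $O(e^{-cm})$, so $\psi_X$ is holomorphic. Finally $\psi_X(0)=1$, because $Z_n(0)=1$.
\end{proof}

\subsection{Fourier inversion}
From here on the method is classical; compare \cite{BR,CS}. Put
\[
v=\Lambda'(0),\qquad\sigma^2=\Lambda''(0),\qquad\Lambda_3=\Lambda'''(0),\qquad b_X=\psi_X'(0).
\]
Theorem \ref{laplace}(1) and Cauchy's estimates give $\EE Y_n=nv+b_X+O(\theta^n)$ and $\operatorname{Var}Y_n=n\sigma^2+O(1)$.

If $\sigma$ were zero, we would have $|Z_n(it)|\ge1-Ct^2$ for all $n$, contradicting Theorem \ref{laplace}(2). So $\sigma>0$, and by (1) the variables $(Y_n-nv)/\sigma\sqrt n$ are asymptotically standard normal. As $Y_n\ge0$, this forces $v>0$. Chebyshev's exponential inequality and the Borel--Cantelli lemma give $Y_n/n\to v$ almost surely, so $v$ is the constant of \cite{Vi}.

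Choose $\delta_2<\delta_0/2$ so that, for real $|u|,|t|\le\delta_2$,
\begin{equation}\label{gauss}
\Lambda''(u)>0,\qquad\psi_X(u)>0,\qquad\re\Lambda(u+it)\le\Lambda(u)-ct^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
Choose $\delta$ so that each $a\in[v-\delta,v+\delta]$ equals $\Lambda'(u)$ for some $|u|<\delta_2$. Define $I(a)=ua-\Lambda(u)$ and $A_X(a)=\psi_X(u)$. Then $I'(a)=u$ and $I''(a)=1/\Lambda''(u)$.

By compactness it suffices to prove the formula along a sequence $a_n\to a$, with corresponding parameters $u_n\to u$. Define measures on $\mathbb R$ by
\[
\int F\,d\pi_n=\sqrt n\,e^{nI(a_n)}\,\EE\big[e^{u_n(Y_n-na_n)}F(Y_n-na_n)\big].
\]
Let $F$ be continuous and integrable, with compactly supported Fourier transform $\widehat F$. Then
\[
\int F\,d\pi_n=\frac{\sqrt n}{2\pi}\int\widehat F(t)\,e^{-n\Lambda(u_n)-itna_n}\,Z_n(u_n+it)\,dt.
\]
The range $|t|\ge\delta_2$ is negligible by Theorem \ref{laplace}(2). On the rest, use Theorem \ref{laplace}(1), replace $t$ by $t/\sqrt n$, and apply dominated convergence by means of \eqref{gauss}. The limit is
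\[
\frac{\psi_X(u)}{\sqrt{2\pi\Lambda''(u)}}\int F(y)\,dy.
\]
Convergence on these test functions implies that $\pi_n$ converges vaguely to this multiple of Lebesgue measure \cite[Theorem 10.7]{Bre}. Integrating $e^{-u_ny}$ over $[0,h]$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{edgeworth}]
The expectation was computed above. Let $\chi_n$ be the characteristic function of $(Y_n-nv)/\sigma\sqrt n$. The error term in Theorem \ref{laplace}(1) is holomorphic and vanishes at $0$, so it is $O(|z|\theta^n)$. For $|t|\le c\sqrt n$, Taylor's formula and \eqref{gauss} give
\[
\chi_n(t)=e^{-t^2/2}\Big(1+\frac{b_X\,it}{\sigma\sqrt n}+\frac{\Lambda_3(it)^3}{6\sigma^3\sqrt n}\Big)+O\Big(\frac{t^2+t^6}{n}\,e^{-ct^2}+|t|\theta^n\Big).
\]
The main term is the Fourier--Stieltjes transform of the expansion in the statement. For any fixed $L$, both it and $\chi_n$ are exponentially small in $n$ on $c\sqrt n\le|t|\le L\sqrt n$, by Theorem \ref{laplace}(2). Esseen's smoothing inequality \cite[XVI.3]{Fe} bounds the error in the distribution function by $C/(L\sqrt n)+O(1/n)$. As $L$ is arbitrary, the expansion follows.

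For the last assertion, fix a measure $\mu_0$ with support $S$ and the space $\mc B$ chosen for it. The operator $\mc L_z$ depends analytically on $z$ and on the weights $\mu(s)$. Hence so does its simple isolated eigenvalue $\lambda(\mu,z)$, near $(\mu_0,0)$. For small real $z$ this eigenvalue equals
\[
\lim_{n\to\infty}\big(\mc L_z^n1(1)\big)^{1/n}=\lim_{n\to\infty}\big(\EE e^{zV(\omega_n)}\big)^{1/n},
\]
so it does not depend on the choice of $\mc B$. Its logarithmic derivatives $v$ and $\sigma^2$ at $z=0$ are therefore analytic in $\mu$.
\end{proof}

\subsection{Far from the mean}

\begin{proof}[Proof of Proposition \ref{range}]
Choose two curves of $\mc D$ that fill $\Sigma$. The Dehn twists about them extend over $H$ and generate a non-elementary subgroup. Let $\mu_0$ be uniform on these twists and their inverses, and let $\mu_1$ be uniform on a finite symmetric generating set of $G$. Put $\mu=(1-\eta)\mu_0+\eta\mu_1$.

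Lemma \ref{lyapunov} uses only \eqref{maher}, so it applies to $\mu_0$. It gives $\ep$ and $n_0$ such that $\EE e^{-\ep|\omega_{n_0}x|}\le\frac14e^{-\ep|x|}$ for all $x$, when $\eta=0$. For small $\eta$ the same bound holds with $\frac14+n_0\eta e^{C\ep n_0}\le\frac12$ in place of $\frac14$. Iterating, we get the first estimate in \eqref{maher} with constants independent of $\eta$.

As in \eqref{cyclic}, outside an event of probability $Ce^{-c_*n}$ we then have $\lim_k|\omega_n^k|/k\ge\kappa'n$. Brock's theorem \cite{Br03} gives $V(f)\ge c|f|-C$. With \eqref{iteration}, it follows that
\[
\PP\big[\vol(T_{\omega_n})\le a_*n\big]\le Ce^{-c_*n},
\]
where $a_*,c_*>0$ do not depend on $\eta$.

Fix a small $\eta>0$ with $-\log(1-\eta)<c_*$, and fix $0<a<\min\{a_*,v(\mu)\}$. Put $k=\lfloor an/v\rfloor$. With probability at least $(1-\eta)^n$, the first $n-k$ letters all extend over $H$. In that case $M_{\omega_n}$ is homeomorphic to the Heegaard splitting defined by the last $k$ letters, which are independent of the others. Since $an=kv+O(1)$, Theorem \ref{local} gives
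\[
\PP\big[an\le\vol(M_{\omega_n})\le an+1\big]\ge c\,(1-\eta)^n/\sqrt n
\]
for large $n$. Comparing the two estimates proves the proposition.
\end{proof}

\section{Some questions}\label{sec:qn}

Dehn twists were our only source of small differences of volumes, and this is one reason for assuming that $S$ generates the whole group.

\begin{qn}
Can the volumes of the pseudo-Anosov mapping tori of a non-elementary subgroup of $G$ all lie in a discrete subgroup of $\mathbb R$?
\end{qn}

We have treated windows of fixed length and measures of finite support.

\begin{qn}
Does Theorem \ref{local} hold for windows of length $n^{-k}$, for every $k$? Does its Gaussian case hold when $\mu$ has only a finite second moment?
\end{qn}

The obstruction in Proposition \ref{range} lies below the mean.

\begin{qn}
Does Theorem \ref{local} extend to all attainable levels $a>v$, or can the rate function have a phase transition there?
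\end{qn}

\end{document}
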